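\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\indent\sc Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}

\begin{document}

\begin{center}
{\Large A central limit criterion for the range of a random walk}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $R_n$ be the number of sites visited up to time $n$ by an arbitrary random walk on $\Z^d$. We give a necessary and sufficient condition for $R_n$ to be asymptotically normal under some centring and norming, assuming no moment, symmetry or regular variation. Let $W$ be the conditional expectation, given the first loop at the origin, of the number of its sites that are visited again later. Then $R_n$ is asymptotically normal if and only if the walk is transient and $1+\int_0^xP[W>t]dt$ is slowly varying. In this case the invariance principle holds, and we identify the norming constants. The norming $\sqrt n$ occurs if and only if $\sum_yG(y)^2G(-y)<\infty$, where $G$ is the Green function. For a walk on $\Z$ with a finite positive mean, the criterion says that the negative part of the step is attracted to the normal law.
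\end{abstract}

\section{Introduction and results}

Let $X$ be a $\Z^d$-valued random variable that is not a.s.\ zero, and let $X_i$, $i\in\Z$, be independent copies of it. Define the two-sided walk by $S_0=0$ and $S_i-S_{i-1}=X_i$, write $S[i,j]=\{S_i,\dots,S_j\}$, and put
$$R_n=\#S[0,n],\qquad \tau=\inf\{n\ge1:S_n=0\},\qquad \ga=P[\tau=\infty].$$
We suppose throughout that $\ga<1$, since otherwise $R_n=n+1$. We say that the range is {\it asymptotically normal} if $(R_n-a_n)/b_n$ converges in law to $N(0,1)$ for some constants $a_n$ and $b_n>0$.

The study of $R_n$ began with Dvoretzky and Erd\H{o}s \cite{DE}. The law of large numbers holds for every walk: $R_n/n\to\ga$ a.s., by the theorem of Kesten, Spitzer and Whitman \cite[Section 4]{S}. The central limit theorem has been obtained class by class. Jain and Orey \cite{JO} proved it in 1968 for strongly transient walks, those with $\sum nP[S_n=0]<\infty$. Jain and Pruitt \cite{JP1,JP2} extended it to walks of dimension at least three. Le Gall \cite{LG} found a non-normal limit for centred planar walks of finite variance. Le Gall and Rosen \cite{LR} treated walks attracted, without centring, to a stable law of index $\alpha$, and found that the normal regime is $\alpha\le 2d/3$; see \cite{CSS} for a functional version.

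In dimensions one and two both behaviours therefore occur, and these results leave open the question of which walks have an asymptotically normal range. They do not cover, for instance, weakly transient walks with irregular tails, walks with a drift and a heavy tail in the opposite direction, or asymmetric Cauchy walks. This paper answers the question for all walks.

We need some notation. Put
$$T_y=\inf\{n\ge0:S_n=y\},\qquad F(y)=P[T_y<\infty],\qquad G(y)=\sum_{n\ge0}P[S_n=y],$$
so that $F=\ga G$ for a transient walk. The {\it first loop} is the set $L=\{S_1,\dots,S_{\tau-1}\}$ if $\tau<\infty$, and $L=\emptyset$ otherwise. Its weight, and the weight of its part not visited in the past, are
$$W=\sum_{y\in L}F(y),\qquad W_\infty=\sum_{y\in L\setminus S(-\infty,0]}F(y).$$
For $x>0$ put
$$\ell(x)=1+E[W\wedge x],\qquad V(x)=\ga(1-\ga)+2E[W_\infty\wedge x].$$
We write s.v.\ for slowly varying at infinity. We call the walk {\it skip-free} if the group generated by its steps can be identified with $\Z$ in such a way that $X\le1$ and $EX>0$. For such a walk $R_n$ is essentially $S_n$.

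\medskip\noindent
{\bf Theorem.} {\it The following are equivalent.
\begin{itemize}
\item[\rm(a)] The range is asymptotically normal.
\item[\rm(b)] The walk is transient and $\ell$ is s.v.
\item[\rm(c)] For some $b_n>0$ the process $(R_{\lfloor nt\rfloor}-\ga\lfloor nt\rfloor)/b_n$, $0\le t\le1$, converges in law in $D[0,1]$ to a standard Brownian motion.
\end{itemize}
If these hold and the walk is not skip-free, then one may take for $b_n$ the positive root of
\begin{equation}\label{bn}
b^2=nV(b),
\end{equation}
and $ER_n-\ga n=o(b_n)$.}

\medskip
Condition (b) is expressed through the law of one loop. In the next two results it reduces to a condition on the Green function and on the step distribution, respectively.

\begin{corollary}\label{c1}
The range is asymptotically normal with $b_n=\sigma\sqrt n$ for some $\sigma>0$ if and only if
$$\sum_yG(y)^2G(-y)<\infty .$$
\end{corollary}

\begin{corollary}\label{c2}
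Let $d=1$, $E|X|<\infty$ and $EX>0$. Then the range is asymptotically normal if and only if
\begin{equation}\label{K0}
K_0(x):=1+\sum_{1\le t\le x}tP[X\le-t]\quad\mbox{is s.v.}
\end{equation}
\end{corollary}

\begin{rem}\label{r1}
If $Z\ge0$ and $c>0$, then $c+E[Z\wedge x]$ is s.v.\ if and only if $xP[Z>x]=o(c+E[Z\wedge x])$. This follows from the monotonicity of the tail, and we use it without further mention. Unless $Z=0$ a.s., it is the classical condition for $Z$ to be {\it relatively stable}, that is, for normed sums of its copies to tend to 1 in probability \cite[Section 8.8]{BGT}. Thus the central limit theorem for the range is equivalent to a weak law of large numbers for the weights of loops.
\end{rem}

\begin{rem}
Several ingredients of the proof are known. The splitting of the range into two independent ranges and an intersection is taken from \cite{LG}. Decompositions into a martingale and a Green potential of the past, like (\ref{dec}) below, were used by Asselah and Schapira \cite{AS} to study deviations. They are discrete relatives of the Tanaka--Rosen formula used by Yor \cite{Y}. Lemma \ref{l4} is a truncated counterpart of the variance computations in \cite{JO,JP1}. The truncation is needed because, as Corollary \ref{c2} indicates, without symmetry the range may lose many sites in a single rare event.
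\end{rem}

Section 2 introduces the martingale and collects estimates for the first loop. Section 3 relates $V$ to a truncated quadratic variation of the martingale. The Theorem and its corollaries are proved in Section 4, which ends with two examples. The letters $c$ and $C$ denote positive constants that may depend on the walk and change from line to line.

\section{A martingale and lemmas on the first loop}

In Sections 2 and 3 the walk is transient unless the contrary is stated.

\medskip
{\bf 2.1.} Put $Y_n=R_n-\ga n$, $Z_i=R_i-R_{i-1}$, $\F_n=\sigma(X_1,\dots,X_n)$ and
$$\Phi_i=\sum_{y\in S[0,i]}F(y-S_i),\qquad \Psi_i=\Phi_i-Z_i=\sum_{y\in S[0,i-1]}F(y-S_i),\qquad U_i=\Phi_{i-1}-\ga .$$
Then $1\le\Phi_i\le i+1$ and $\Psi_i,U_i\ge0$. Since $EF(z-X)=F(z)-\ga{\bf1}(z=0)$, the variables $D_i=\Psi_i-U_i$ are martingale differences. With $M_n=D_1+\dots+D_n$ we have
\begin{equation}\label{dec}
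Y_n=\Phi_n-M_n .
\end{equation}
Put $q_n=P[n<\tau<\infty]$ and $e_n=EY_n=E\Phi_n$. Reversing the order of the steps gives $EZ_i=\ga+q_i$ and
\begin{equation}\label{en}
e_n=1+q_1+\dots+q_n=\sum_yF(y)P[T_{-y}\le n].
\end{equation}
In particular $e_n$ is non-decreasing, and it dominates both $nq_n$ and $E[\tau\wedge n;\tau<\infty]$.

Let $T$ be a bounded stopping time and let $Y'$ be the copy of $Y$ built from the steps after $T$. Then
\begin{equation}\label{re}
Y_{T+k}-Y_T=Y'_k-O,\qquad O\ge0,\qquad E[O\mid\F_T]\le\Phi_T,
\end{equation}
where $O=\#(S[0,T]\cap S[T,T+k])$.

\medskip
{\bf 2.2.} We first compare $W$ with $W_\infty$, and then show that long loops of small weight are rare.

\begin{lemma}\label{l1}
If the walk is not skip-free, there is $c_0\in(0,1)$ such that
$$c_0P[W>x]\le P[W_\infty>c_0x]\qquad(x>0).$$
Consequently $V\asymp\ell$, and $V$ is s.v.\ if and only if $\ell$ is.
\end{lemma}

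\begin{proof}
We claim that $\theta:=\sup_{y\ne0}F(y)<1$. We may suppose that the steps generate $\Z^d$. By the renewal theorem \cite[Section 24]{S}, $F(y)\to0$ as $|y|\to\infty$ unless $d=1$ and $X$ has a finite non-zero mean. In that case, say with $EX>0$, $F$ tends to 0 at $-\infty$ and has a positive limit at $+\infty$. Let $\pi(z)$ be the probability that $z$ is a strict ascending ladder height. Then
$$1-F(y)\ge\pi(y-1)\,P[X\ge2]\,P[\inf_{n\ge0}S_n=0].$$
The last two factors are positive and $\pi$ has a positive Ces\`aro limit. Thus $\limsup_{|y|\to\infty}F(y)<1$ in all cases. Since $F(z)=1$ would imply $F(kz)=1$ for all $k\ge1$, the claim follows.

The past is independent of $L$ and contains $y$ with probability $F(-y)$. Put $c_0=(1-\theta)/2$. Then $E[W_\infty\mid L]\ge2c_0W$ while $W_\infty\le W$, so that $P[W_\infty\ge c_0W\mid L]\ge c_0$. This proves the inequality. The other assertions follow from it and $W_\infty\le W$.
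\end{proof}

\begin{lemma}\label{l2}
For all $n\ge1$ and $x>0$,
$$q_{2n}\le\frac14q_n+\frac1\ga P[W>x]+\frac{4x}{\ga n}.$$
\end{lemma}

\begin{proof}
By (\ref{en}),
$$nq_{2n}\le e_{2n}-e_n=\sum_{y\ne0}F(y)P[n<T_{-y}\le2n].$$
The terms with $F(y)\le\de$ contribute at most $\de n$. For $y\neq0$ we have $F(y)\le P[T_y<\tau]+(1-\ga)F(y)$, whence
\begin{equation}\label{hit}
\ga F(y)\le P[T_y<\tau]\le F(y).
\end{equation}
By the strong Markov property the remaining terms therefore contribute at most $EN/\ga$, where $N$ is the number of $y\in L$ with $F(y)>\de$ and $n<\tau-T_y\le2n$. Now $N\le n\wedge(W/\de)$, and $N=0$ unless $n<\tau<\infty$. Hence $EN\le nP[W>x]+xq_n/\de$. Take $\de=4x/(\ga n)$.
\end{proof}

{\bf 2.3.} The next lemma will yield Corollary \ref{c2} and the skip-free case of the Theorem.

\begin{lemma}\label{l3}
Let $d=1$, $E|X|<\infty$ and $EX>0$. Then $\ell$ is s.v.\ if and only if (\ref{K0}) holds, and $\ell$ is bounded if and only if $K_0$ is.
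\end{lemma}

\begin{proof}
If $X\ge0$, then $\ell=K_0=1$. Otherwise we may suppose that the walk is irreducible on $\Z$. The renewal theorem then gives $F(y)\ge c$ for all $y\ge0$. Put $\eta=-\inf_{n\ge0}S_n$ and $\mu(y)=P[\eta\ge y]$. Stopping at the first entrance into $(-\infty,-y]$ shows that $F(-y)\ge c\mu(y)$. So by (\ref{hit}),
\begin{equation}\label{inL}
P[y\in L]=P[T_y<\tau]F(-y)\ge c_1\mu(y)\qquad(y\ge1)
\end{equation}
for some $c_1>0$. Let $x$ be a positive integer. If $W>2x$, then $L\not\subset[-x,x]$, so
\begin{equation}\label{Wup}
P[W>2x]\le2\mu(x).
\end{equation}
Also $W\ge c\,\#(L\cap[1,\infty))$. Together with (\ref{inL}) and (\ref{Wup}) this gives $\ell(x)\asymp E[\eta\wedge x]$. By (\ref{Wup}), $\ell$ is s.v.\ if $E[\eta\wedge x]$ is.

For the converse let $N=\#(L\cap(x,2x])$. Then $N\le x$ and $P[N>0]\le\mu(x)$, and hence
$$c_1x\mu(2x)\le EN\le\tfrac14c_1x\mu(x)+xP[W>cx].$$
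If $\ell$ is s.v., it follows that the finite number $\limsup_k2^k\mu(2^k)/\ell(2^k)$ is at most half of itself. So it vanishes, and $E[\eta\wedge x]$ is s.v.

Now $\eta$ is a geometric sum of copies of $H$, the modulus of the first strict descending ladder height conditioned to exist. Therefore $1-Ee^{-s\eta}\sim C(1-Ee^{-sH})$ as $s\downarrow0$. It follows that $E[\eta\wedge x]\asymp E[H\wedge x]$, and by Karamata's Tauberian theorem one of these is s.v.\ if and only if the other is. By duality \cite[Chapter XII]{F}, $P[H\ge y]$ is a constant multiple of $\sum_{z\ge0}u(z)P[X\le-y-z]$, where $u$ is the renewal sequence of the weak ascending ladder heights. As $\sum_{z\le k}u(z)\asymp k+1$, summation by parts gives
$$P[H\ge y]\asymp\sum_{t\ge y}P[X\le-t].$$
Hence $\ell(x)\asymp K_0(x)+K_1(x)$, where $K_1(x)=x\sum_{t>x}P[X\le-t]$, and $\ell$ is s.v.\ if and only if $K_1=o(K_0)$. Since $K_0+K_1$ increases to $K_0(\infty)$, the assertion on boundedness follows. If $K_1=o(K_0)$, then (\ref{K0}) holds because $K_0(2x)-K_0(x)\le2K_1(x)$. Conversely (\ref{K0}) gives $t^2P[X\le-t]=o(K_0(t))$, and then $K_1=o(K_0)$ by Karamata's theorem.
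\end{proof}

\section{The truncated quadratic variation}

For an interval $J\subset[0,\infty)$ put
$$B_i(J)=\int_{U_i}^{\Psi_i}(\Psi_i-t){\bf1}_J(t)\,dt,\qquad A_n(J)=\sum_{i=1}^nB_i(J).$$
We write $B_i(x)$ and $A_n(x)$ when $J=[0,x]$. These quantities are additive in $J$, and $0\le B_i(J)\le D_i^2/2$, with equality on the right if $U_i,\Psi_i\in J$.

If $J$ contains $[U_i-a,U_i+a]\cap[0,\infty)$, then $2B_i(J)\ge D_i^2\wedge a|D_i|$. Let $H_i\in\{0,1\}$ be predictable and suppose that this inclusion holds whenever $H_i=1$. Davis's inequality \cite{D}, which bounds the expected maximum of a martingale by a multiple of its expected square function, then gives
\begin{equation}\label{dav}
E\max_{k\le n}\Big|\sum_{i\le k}H_iD_i\Big|\le C\Big(\sqrt{EA_n(J)}+\frac{EA_n(J)}a\Big).
\end{equation}

\medskip
{\bf 3.1.} The following estimate explains the role of $V$.

\begin{lemma}\label{l4}
If the walk is not skip-free, then for all $n\ge1$ and $x\ge e_n$,
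$$\big|2EA_n(x)-nV(x)\big|\le Ce_n\Big(x+\frac{nV(x)}x\Big).$$
\end{lemma}

\begin{proof}
Let $\phi(y)=\int_0^y(t\wedge x)dt$, and for $y\ge1$ put
$$\chi(y)=\phi(y)-\phi(y-1),\qquad \kappa(y)=\ga\phi(y-1)+(1-\ga)\phi(y)-\phi(y-\ga).$$
Then $0\le\chi\le x$, and for $w\ge0$,
\begin{gather}
(w\wedge x)(1-y/x)\le\chi(y+w)-\chi(y)\le w\wedge x,\label{chi}\\
\ga(1-\ga)(1-y/x)\le2\kappa(y)\le\ga(1-\ga).\label{kap}
\end{gather}
By Taylor's formula, and since $Z_i\in\{0,1\}$,
\begin{align*}
\phi(\Psi_i)-\phi(U_i)&=\phi'(U_i)D_i+B_i(x),\\
\phi(U_{i+1})-\phi(\Psi_i)&=(Z_i-\ga)\chi(\Phi_i)-\kappa(\Phi_i).
\end{align*}
We sum over $i$ and use $0\le E\phi(U_{n+1})-\phi(U_1)\le xe_n$ to get
\begin{equation}\label{tan}
EA_n(x)=\sum_{i=1}^nE\kappa(\Phi_i)+\sum_{i=1}^nE[(\ga-Z_i)\chi(\Phi_i)]+O(xe_n).
\end{equation}

Put
$$\Phi_j^-=\sum_{y\in S[-j,0]}F(y),\qquad W_j=\sum_{y\in L\setminus S[-j,0]}F(y).$$
The variable $\Phi_j^-$ has the law of $\Phi_j$ and is independent of $(L,\tau)$. If $Z_i=0$, decompose the path at the last time $j<i$ with $S_j=S_i$, and shift $j$ to 0. This gives
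$$\sum_{i=1}^nE[(1-Z_i)\chi(\Phi_i)]=\sum_{j=0}^{n-1}E[\chi(\Phi^-_j+W_j);\tau\le n-j].$$
Replacing $\tau\le n-j$ by $\tau<\infty$ changes the right side by at most $x(q_1+\dots+q_n)$. Moreover $(1-\ga)E\chi(\Phi_j)=E[\chi(\Phi_j^-);\tau<\infty]$, and $W_j=0$ on $\{\tau=\infty\}$. So the second sum in (\ref{tan}) equals $\Sigma+O(xe_n)$, where
$$\Sigma=\sum_{j=0}^{n-1}E\big[\chi(\Phi_j^-+W_j)-\chi(\Phi_j^-)\big].$$

Since $W_\infty\le W_j\le W$ and $W$ is independent of $\Phi^-_j$, (\ref{chi}) yields
$$\Sigma\ge nE[W_\infty\wedge x]-n\ell(x)e_n/x .$$
For the upper bound let $\lambda$ be the time of the last visit to 0. Then $F(y)P[j<T_{-y}<\infty]\le P[\lambda>j]$ for every $y$, so that
\begin{align*}
E[W_j\wedge x]-E[W_\infty\wedge x]
&\le xq_n+E\Big[\sum_{y\in L}F(y)P[j<T_{-y}<\infty];\ \tau\le n\Big]\\
&\le xq_n+e_nP[\lambda>j].
\end{align*}
Writing $\lambda$ as the sum of the lengths of the successive loops, we see that
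\begin{equation}\label{last}
E[\lambda\wedge n]\le e_n/\ga .
\end{equation}
Hence $\Sigma\le nE[W_\infty\wedge x]+xe_n+e_n^2/\ga$. Insert the two bounds for $\Sigma$ and (\ref{kap}) in (\ref{tan}), and use $\ell\le CV$.
\end{proof}

{\bf 3.2.} Put $Y_n^*=\max_{i\le n}Y_i$ and $m_n=\|Y_n^*\|_3$. Note that $Y_n^*\ge1$ and $m_n\ge e_n$. We next bound $A_n(x)$ in terms of the upward fluctuations of $Y$ alone.

\begin{lemma}\label{l5}
For $x\ge1$ and every stopping time $T\le n$,
$$E[A_n(x)-A_T(x)\mid\F_T]\le C(x+m_n)^2.$$
\end{lemma}

\begin{proof}
Observe that $B_i(x)\le x(\Phi_i+x)$, and that $B_i(x)=0$ if both $\Phi_{i-1}$ and $\Phi_i$ exceed $x+1$. So while we wait for $\Phi$ to enter $[0,x+1]$, the process $A(x)$ increases by at most $x(2x+1)$. We may therefore suppose that $\Phi_T\le x+1$.

Put $z=x+1+m_n$. By (\ref{dec}) and (\ref{re}), $E[\Phi_\sigma\mid\F_T]\le z$ for every stopping time $\sigma\in[T,n]$. Also $M_n-M_T\ge-\Phi_T-\max_{k\le n}Y'_k$, whence $E[\,|M_n-M_T|\mid\F_T]\le2z$.

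Let $\sigma$ be the first $i>T$ with $\sum_{T<l\le i}D_l^2>144z^2$, and let $T'$ be the first $i\ge\sigma$ with $\Phi_i\le x+1$, both truncated at $n$. Burkholder's inequality \cite{B} states that the square function of a martingale exceeds $t$ with probability at most $3/t$ times its $L^1$ norm. Hence $P[T'<n\mid\F_T]\le1/2$. Furthermore
$$A_{T'}(x)-A_T(x)\le72z^2+x(\Phi_\sigma+x)+x(2x+1),$$
and the right side has conditional mean at most $Cz^2$. On $\{T'<n\}$ we repeat the argument from $T'$. Summing the resulting geometric series proves the lemma.
\end{proof}

Lemmas \ref{l4} and \ref{l5} show that, if the walk is not skip-free, there is a constant $C_0$ such that
\begin{equation}\label{low}
nV(x)\le Cx^2\qquad\mbox{whenever}\quad x\ge C_0m_n .
\end{equation}

{\bf 3.3.} The point of the next two lemmas is that the factors $4/3$ and $7/5$ are smaller than $\sqrt2$.

\begin{lemma}\label{l6}
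Let the walk be transient or recurrent. If $y\ge0$ and $P[Y_n>y]\le10^{-3}$, then $m_{2n}\le\frac43m_n+y$.
\end{lemma}

\begin{proof}
Let $\xi=(Y_n-y)^+$, so that $\xi\le Y_n^*$. By (\ref{re}), $Y^*_{2n}\le y+\max(Y_n^*,\xi+\xi')$, where $\xi'$ is a copy of $Y_n^*$ independent of $\F_n$. The cube of this maximum is at most $(Y_n^*)^3+\xi'^3+3\xi^2\xi'+3\xi\xi'^2$. H\"older's inequality gives $E\xi^2\le m_n^2/10$ and $E\xi\le m_n/100$. So the mean of the cube is at most $2.33\,m_n^3<(\frac43m_n)^3$.
\end{proof}

\begin{lemma}\label{l7}
Suppose that the walk is not skip-free. For every $K$ there is $C_K$ such that, if $r\ge e_n$ and $nV(r)\le Kr^2$, then $m_{2n}\le\frac75m_n+C_Kr$.
\end{lemma}

\begin{proof}
Here constants may depend on $K$. Put $x=2000(m_n+r)$ and $\zeta=\inf\{i:\Phi_i>x\}$. Since $E\Phi_{\zeta\wedge n}=EY_{\zeta\wedge n}\le m_n$, we have $P[\zeta\le n]\le1/2000$. By concavity $V(2x)\le2xV(r)/r$, so Lemma \ref{l4} gives $EA_n(2x)\le Cxr$. Then (\ref{dav}), with $a=x$ and $H_i={\bf1}(i\le\zeta)$, gives $E|M_{\zeta\wedge n}|\le C\sqrt{xr}$.

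On $\{\zeta>n\}$ we have $Y_n\le\Phi_n+|M_{\zeta\wedge n}|$. By Markov's inequality Lemma \ref{l6} applies with $y=C\sqrt{xr}$, and this is at most $m_n/15+C_Kr$.
\end{proof}

\section{Proof of the Theorem}

{\bf 4.1.} {\it Preliminary lemmas.} The first lemma is stated along subsequences because it is used for necessity as well as for sufficiency.

\begin{lemma}\label{l8}
Let the walk be transient and not skip-free. Suppose that, as $n\to\infty$ along some sequence, numbers $b=b(n)>0$ satisfy
\begin{equation}\label{flat}
nV(\ep b)/b^2\longrightarrow\sigma^2\in[0,\infty)\qquad\mbox{for each}\quad0<\ep\le1 .
\end{equation}
Then along this sequence $e_n=o(b)$, and $Y_{\lfloor nt\rfloor}/b$ converges in law in $D[0,1]$ to $\sigma$ times a standard Brownian motion.
\end{lemma}

\begin{proof}
Constants may now depend on the sequence. Put $r_k=b\sqrt{k/n}$. Since $V\ge\ga(1-\ga)$, we have $r_1\ge c$.

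\smallskip
{\it Step 1: bounds for $e_k$ and $m_k$.} For $k\le n$ we have $kV(r_k)\le kV(b)\le Cr_k^2$, and so $P[W>r_k]\le\ell(r_k)/r_k\le Cr_k/k$. Lemma \ref{l2} gives $q_{2k}\le q_k/4+Cr_k/k$. By induction along the powers of 2 and monotonicity, $q_k\le Cr_k/k$, and hence $e_k\le Cr_k$. Now Lemma \ref{l7} gives $m_{2k}\le\frac75m_k+Cr_k$, and another induction shows that
\begin{equation}\label{mk}
e_k\le m_k\le Cb\sqrt{k/n}\qquad(1\le k\le n).
\end{equation}

By Lemma \ref{l1} and (\ref{flat}), for each fixed $\ep\in(0,1]$,
$$P[W>\ep b]\le C\,\frac{V(c_0\ep b)-V(c_0\ep b/2)}{\ep b}=o(b/n).$$
Let $0<\de<1/2$ and let $k$ be a power of 2 in $[\de n,2\de n]$. Applying Lemma \ref{l2} $j$ times with $x=\ep b$ yields
$$q_k\le4^{-j}q_{k/2^j}+CP[W>\ep b]+C\ep b/k.$$
Thus $\limsup nq_k/b\le C2^{-3j/2}\de^{-1/2}+C\ep/\de$. Since $j$ and $\ep$ are arbitrary, $nq_k=o(b)$. As $e_n\le e_k+nq_k\le Cb\sqrt\de+o(b)$, we conclude that $e_n=o(b)$.

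\smallskip
{\it Step 2: $\max_{i\le n}\Phi_i/b\to0$ in probability.} Let $\omega(\de)$ be the maximum of $Y_j-Y_i$ over $0\le i\le j\le n$ with $j-i\le\de n$. Each such interval $[i,j]$ splits into dyadic intervals, at most two of each length. By (\ref{re}) and (\ref{mk}),
\begin{equation}\label{mod}
\|\omega(\de)\|_3\le2\sum_{l\ge0:\,2^l\le\de n}(n/2^l)^{1/3}m_{2^l}\le Cb\,\de^{1/6}.
\end{equation}
By Lemma \ref{l4} and Step 1, $2EA_n(\ep b)/b^2\to\sigma^2$ for each $\ep\in(0,1]$. Therefore
\begin{equation}\label{band}
EA_n([\ep b,b])=o(b^2).
\end{equation}
Fix $\ep\le1/6$, and put $a=\ep b$, $\zeta=\inf\{i:\Phi_i>5a\}$ and
$$N_k=\sum_{i\le k\wedge\zeta}{\bf1}(U_i\ge2a)D_i .$$
Each of the following events has probability tending to 1.
\begin{itemize}
\item[(i)] $\max_{k\le n}|N_k|\le a/4$. This follows from (\ref{dav}) and (\ref{band}).
\item[(ii)] No $i\le n$ has $U_i<2a$ and $\Psi_i>3a$. Indeed such an $i$ would have $B_i([a,b])\ge a^2/2$.
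\item[(iii)] $\Phi_j\le2a$ for all multiples $j\le n$ of $\lfloor\de n\rfloor$. This holds because $e_n=o(b)$.
\end{itemize}
Suppose that all three occur and that $\zeta\le n$. Let $\rho$ be the last $i\le\zeta$ with $U_i<2a$. By (iii), $\zeta-\rho\le\de n$. By (\ref{dec}), (i) and (ii),
$$5a<\Phi_\zeta=\Phi_\rho+(N_\zeta-N_\rho)+(Y_\zeta-Y_\rho)\le3a+1+a/2+\omega(\de).$$
So $\omega(\de)>a$ when $n$ is large, and (\ref{mod}) gives $\limsup P[\zeta\le n]\le C\de^{1/2}\ep^{-3}$. Letting $\de\downarrow0$ completes this step.

\smallskip
{\it Step 3: tightness.} Since $EY_k\ge0$, we have $E|Y_k|\le2m_k$. By Step 2 the overlap $O$ in (\ref{re}) is $o(b)$ in probability, uniformly over $k$ and over stopping times $T\le n$. Together with (\ref{mk}), this verifies Aldous's tightness criterion \cite{A} for $Y_{\lfloor nt\rfloor}/b$. It also shows that every subsequential limit has stationary independent increments. The limit is continuous, because the jumps of $Y$ are bounded by 1. It is therefore a Brownian motion with some drift $\alpha$ and variance parameter $s^2\ge0$. We pass to such a subsequence and show that $\alpha=0$ and $s^2=\sigma^2$.

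\smallskip
{\it Step 4: the parameters.} Now let $\zeta=\inf\{i:\Phi_i>b/2\}$, $\hat M_k=M_{k\wedge\zeta}/b$ and $A'=A_n([b/2,b])$. By Step 2, $-\hat M_{\lfloor nt\rfloor}$ has the same limit as $Y_{\lfloor nt\rfloor}/b$. By (\ref{band}), $EA'=o(b^2)$. Note that
\begin{equation}\label{big}
B_i([b/2,b])\ge b\Psi_i/8\qquad\mbox{if}\quad U_i\le b/2,\ \Psi_i>b .
\end{equation}
Hence
$$\sum_{i\le n\wedge\zeta}|D_i|{\bf1}(\Psi_i>b)\le\frac{8A'}b,\qquad\sum_{i\le n\wedge\zeta}D_i^2{\bf1}(\Psi_i\le b)\le2A_n(b).$$
Compensating these two kinds of increments separately, we write $\hat M_n$ as a term tending to 0 in $L^1$ plus a term bounded in $L^2$. So $\hat M_n$ is uniformly integrable, and $\alpha=0$.

The same bounds show that the largest jump of $\hat M$ has bounded mean. For martingales with this property, convergence in law entails convergence of the quadratic variations \cite[Corollary VI.6.30]{JS}. On $\{\zeta>n\}$ the quadratic variation of $\hat M$ up to time $n$ equals $2A_n(b/2)/b^2$. So this variable tends to $s^2$ in probability, while its mean tends to $\sigma^2$. It remains to show that it is uniformly integrable.

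If $\Psi_i\le b$, then $B_i(b/2)\le b^2$. If $\Psi_i>b$, then either $U_i>b/2$ and $B_i(b/2)=0$, or $B_i(b/2)\le b\Psi_i/2\le4A'$ by (\ref{big}). Apply Lemma \ref{l5} at the first time that $A(b/2)$ exceeds $Kb^2$. Using (\ref{mk}) we obtain
$$E\big(A_n(b/2)-Kb^2\big)^+\le4EA'+Cb^2P[A_n(b/2)>Kb^2]\le o(b^2)+Cb^2/K,$$
as required.
\end{proof}

The second lemma will serve to determine the centring constants in (a). Put $I_n=\#(S[-n,0]\cap S[0,n])$.

\begin{lemma}\label{l9}
For any walk, transient or recurrent, $P[I_{2n}=I_n]\ge c>0$ for all large $n$ that are powers of 2.
\end{lemma}

\begin{proof}
Let $\xi_i$ be a coordinate of $S_i$ that is not identically zero. Put $h=n/16$, and let $t$ be a median of $\max_{0\le i\le h}|\xi_i|$. For large $n$ we have $t>0$. Let $\varrho=\inf\{i\ge0:|\xi_i|\ge t\}$. Changing the sign of $\xi$ if necessary, we may suppose that $P[\varrho\le h,\ \xi_\varrho>0]\ge1/4$. We claim that the event
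\begin{equation}\label{good}
\xi_{2h}\ge t,\qquad-t\le\xi_i\le\xi_{2h}+4t\quad(0\le i\le2h)
\end{equation}
has probability at least $2^{-11}$.

Suppose first that $P[\varrho\le h/2,\ \xi_\varrho>0]\ge1/8$. Require three such passages in succession, and then that $\xi$ stay within $2t$ of its position for $2h$ further steps. The last requirement has probability at least $1/4$. In the other case $P[h/2<\varrho\le h,\ \xi_\varrho>0]\ge1/8$. Require two such passages, and then that $\xi$ stay within $t$ of its position for $h$ further steps. In both cases (\ref{good}) holds, which proves the claim.

Divide $[-2n,2n]$ into 32 blocks of length $2h$. With probability bounded below, the increments in every block satisfy (\ref{good}). In that event $\xi_i\le4t<7t\le\xi_j$ for $-2n\le i\le0$ and $n\le j\le2n$. Likewise $\xi_i\le-4t<-t\le\xi_j$ for $-2n\le i\le-n$ and $0\le j\le2n$. Hence $I_{2n}=I_n$.
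\end{proof}

{\bf 4.2.} {\it Proof of the Theorem and its corollaries.} Obviously (c) implies (a).

\smallskip
{\it The skip-free case.} Here $R_n=\max_{0\le i\le n}S_i-\min_{0\le i\le n}S_i+1$, the sequence $R_n-S_n$ is tight, and $\ga=EX$. So (a) holds if and only if $X$ is attracted to the normal law. This is the case if and only if (\ref{K0}) holds, which is equivalent to (b) by Lemma \ref{l3}. The invariance principle then holds for $S_i-\ga i$ with some $b_n=o(n)$. On an event of probability tending to 1, a decrease $S_j<S_i$ with $0\le i<j\le n$ requires $j-i=o(n)$. Since the limit process is continuous, $\max_{i\le n}|R_i-S_i|/b_n\to0$ in probability, and (c) follows.

From now on the walk is not skip-free.

\smallskip
{\it Sufficiency.} Assume (b). By Lemma \ref{l1}, $V$ is s.v. Since $V$ is positive and concave, (\ref{bn}) has a unique positive root $b_n$, and $b_n\to\infty$. Thus (\ref{flat}) holds along all $n$ with $\sigma=1$. Lemma \ref{l8} gives (c) and the last assertion of the Theorem.

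\smallskip
{\it Necessity.} Assume (a), and let $n$ run through the powers of 2. Put $\Delta_n=2a_n-a_{2n}$ and $\beta_n=\max(b_n,b_{2n})$. In the identity
\begin{equation}\label{split}
\#S[-n,n]=\#S[-n,0]+\#S[0,n]-I_n
\end{equation}
the left side has the law of $R_{2n}$, and the first two terms on the right are independent copies of $R_n$. So $(I_n-\Delta_n)/\beta_n$ is tight. By Lemma \ref{l9} there is $C_1$ such that, for large $n$,
\begin{equation}\label{dd}
|\Delta_{2n}-\Delta_n|\le C_1(\beta_n+\beta_{2n}).
\end{equation}
Moreover,
\begin{equation}\label{ratio}
b_{2n}/b_n\to\sqrt2\quad\mbox{along any sequence on which }\Delta_n/\beta_n\mbox{ is bounded.}
\end{equation}
To see this, pass to a subsequence on which $(\Delta_n,b_n,b_{2n})/\beta_n\to(\Delta,s,s')$, so that $\max(s,s')=1$. As $I_n\ge0$, (\ref{split}) shows that $N(0,s'^2)$ is stochastically dominated by $N(\Delta,2s^2)$. Comparing both tails forces $s'^2=2s^2$.

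We next rule out the possibility that $|\Delta_n|/\beta_n\to\infty$. In that case (\ref{dd}) would give $\Delta_{2n}/\Delta_n\to1$, so that $\Delta_n$ and $b_n$ would both be $O(n^{1/10})$. Whenever $b_n=o(n)$, the law of large numbers gives $a_n/n\to\ga$, and hence
\begin{equation}\label{cen}
a_n-\ga n=\sum_{j\ge0}2^{-j-1}\Delta_{2^jn}.
\end{equation}
Thus $Y_n/n^{1/10}$ would be tight, and Lemma \ref{l6} would give $m_n=o(\sqrt n)$. For a transient walk this contradicts (\ref{low}), because $V\ge\ga(1-\ga)$. For a recurrent walk it contradicts
$$m_n\ge ER_n\ge n\Big/\sum_{k\le n}P[S_k=0]\ge c\sqrt n,$$
where we used the standard bound $P[S_k=0]\le Ck^{-1/2}$.

So there is $K\ge10C_1$ such that $|\Delta_n|\le K\beta_n$ for infinitely many $n$. Take such an $n$, large. By (\ref{ratio}), $\beta_n=b_{2n}\le\beta_{2n}$. Then (\ref{dd}) gives $|\Delta_{2n}|\le2K\beta_{2n}$, and (\ref{ratio}) gives $\beta_{2n}\ge\frac75\beta_n$. Using (\ref{dd}) once more,
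$$|\Delta_{2n}|\le\big(\tfrac57(K+C_1)+C_1\big)\beta_{2n}\le K\beta_{2n}.$$
By induction $\Delta_n/\beta_n$ is bounded. Hence $b_{2n}/b_n\to\sqrt2$, and $a_n-\ga n=O(b_n)$ by (\ref{cen}).

If $\ga=0$, then $(R_n-a_n)/b_n$ is bounded below, contrary to (a). So the walk is transient. Since $Y_n/b_n$ is tight, Lemma \ref{l6} gives $m_{2n}\le\frac43m_n+Cb_n$, whence $m_n=O(b_n)$. By (\ref{low}), $nV(b_n)\le Cb_n^2$.

For $n=2^k$ put $v_k=V(b_n)$ and $w_k=b_n^2/n$. We know that $v_k$ is eventually non-decreasing, that $v_k\le Cw_k$, and that $w_{k+1}/w_k\to1$. We claim that $v_k/w_k\to1$. Choose integers $l=l(k)\to\infty$ so slowly that $l^2\le k/2$ and $w_j/w_k\to1$ uniformly for $|j-k|\le l^2$. Divide each of the intervals $[k-l^2,k]$ and $[k,k+l^2]$ into $l$ parts of length $l$. In each interval there is a part over which $v$ increases by at most $Cw_k/l$. Let $k^-\le k\le k^+$ be the right endpoints of these two parts. Along either of the sequences $n=2^{k^\pm}$ we then have
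$$n\big(V(b_n)-V(\ep b_n)\big)/b_n^2\to0\qquad\mbox{for each }0<\ep\le1 .$$
So (\ref{flat}) holds along every subsequence on which the bounded quantity $nV(b_n)/b_n^2$ converges, say to $\sigma^2$. By Lemma \ref{l8}, $Y_n/b_n$ converges in law along it to $N(0,\sigma^2)$, and (a) forces $\sigma=1$. Hence $v_{k^\pm}/w_k\to1$, and the claim follows because $v_{k^-}\le v_k\le v_{k^+}$.

Thus $V(b_{2n})/V(b_n)\to1$ while $b_{2n}/b_n\to\sqrt2$. Being monotone, $V$ is s.v., and so is $\ell$ by Lemma \ref{l1}. This completes the proof of the Theorem. \qed

\medskip
Corollary \ref{c2} follows from the Theorem and Lemma \ref{l3}.

For Corollary \ref{c1}, note first that both conditions fail for a recurrent walk. For a transient walk, the norming $\sigma\sqrt n$ occurs if and only if $EW<\infty$. This follows from (\ref{bn}), Lemma \ref{l1} and the convergence of types theorem, or, in the skip-free case, from Lemma \ref{l3}. Finally, by (\ref{hit}),
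$$EW=\sum_{y\ne0}F(y)P[T_y<\tau]F(-y)\asymp\sum_{y\ne0}G(y)^2G(-y).$$
This proves Corollary \ref{c1}. \qed

\medskip
{\bf 4.3.} {\it Examples.} We first show how the Theorem contains the result of Jain and Pruitt. Suppose that $\sup_yP[S_n=y]\le Cn^{-3/2}$, as is the case for every genuinely three-dimensional walk with $\ga<1$. Then $q_n\le Cn^{-1/2}$ and $\sup_yEG(y\pm S_n)\le C(n+1)^{-1/2}$. We have
$$E[W^2;\tau=k]\le2\sum_{0<i\le j<k}E[G(S_i)G(S_j);S_k=0].$$
In each term, bound the transition probability over the longest of the three time intervals by $Ck^{-3/2}$. Summing over the lengths of the other two gives $E[W^2;\tau=k]\le Ck^{-1/2}$. Splitting at $\tau=x^2$ then shows that $xP[W>x]\le C$. By Remark \ref{r1}, $\ell$ is s.v.\ if it is unbounded, and it is trivially s.v.\ otherwise.

In the other direction, the Theorem gives a simple necessary condition. Since $F(y)F(-y)=P[y\in S[0,\lambda]]$, (\ref{last}) shows that the sum of $F(y)F(-y)$ over any $n$ sites is at most $1+e_n/\ga$. If the range is asymptotically normal and the walk is not skip-free, this sum is therefore at most $n^{1/2+o(1)}$.

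Now let the steps generate $\Z$, let $E|X|=\infty$, and suppose that
$$P[X>x]\sim p\Lambda(x)/x,\qquad P[X<-x]\sim(1-p)\Lambda(x)/x,$$
where $\Lambda$ is s.v.\ and $1/2<p<1$. By the arithmetic case of Uchiyama's renewal theorem \cite[Section 4.3]{U}, the walk is transient, and both $G(y)$ and $G(-y)$ are asymptotic to positive multiples of $1/E[|X|\wedge y]$ as $y\to\infty$. Then $\sum_{y=1}^nF(y)F(-y)=n^{1-o(1)}$. So the range of this asymmetric Cauchy walk is not asymptotically normal under any centring and norming.

\end{document}
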